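\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\nm}[1]{\Vert #1\Vert}
\newcommand{\lp}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\lk}{lk}

\begin{document}
\title[Sphere packings of the cubic lattice]{Boundaries and rigidity of sphere packings of the cubic lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every sphere packing of the graph $\Z^3$ in $\R^3\cup\{\infty\}$ has exactly one accumulation point. This solves a problem of Benjamini and Schramm. Moreover, up to a M\"obius transformation, every such packing is a uniformly quasisymmetric image of the standard one. The proof combines a capacity estimate for families of paths with linking numbers.
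\end{abstract}

\maketitle

\section{Introduction}

The potential theory of a planar graph is reflected in its circle packings. By a theorem of He and Schramm \cite{HS}, a one-ended plane triangulation of bounded degree is recurrent if and only if its packings accumulate at a single point of the sphere. For the triangular lattice the packing is even unique up to M\"obius transformations, as shown by Rodin and Sullivan \cite{RS}.

Much less is known in higher dimensions. Benjamini and Schramm \cite{BS2} observed that the radii of a bounded packing in $\R^d$ define a metric of finite $d$-energy, and they deduced that $\Z^{d+1}$ cannot be packed in $\R^d$. Their method was developed further in \cite{BC,Lee,Pan}. They also raised the problem of showing that \emph{every packing of $\Z^3$ in $\R^3$ has at most one accumulation point in $\R^3\cup\{\infty\}$}, compare the lists of problems in \cite{BS2,BC,Ben}. To our knowledge it has remained open. One difficulty is that finite energy controls a packing only along almost every infinite path, and for the $3$-energy on $\Z^3$ the set of all infinite paths is null. Another is that a closed surface of tangent balls has holes, through which other parts of the packing might escape.

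In this paper we solve the problem. Every packing of $\Z^3$ has exactly one accumulation point, and the balls approach it at a universal polynomial rate, see Theorem~\ref{thm:main}. We allow additional tangencies, so the result also covers the contact graphs of the face-centered and body-centered cubic lattices.

We then determine the shape of these packings. They are not unique, but they are unique up to bounded distortion. Once the accumulation point is moved to infinity, neighboring balls have comparable radii, the centers form a quasisymmetric image of $\Z^3$, and a fixed dilation of the balls covers space. All constants are absolute, see Theorem~\ref{thm:rigidity}.

The analytic ingredient is related to an argument of Lenz, Puchert and Schmidt \cite{LPS}, who build on \cite{BS1}. They view the accumulation set of a circle packing as a metric boundary and bound the energy of cut-off functions by area \cite[Theorem~6.2]{LPS}. By adding up cut-off functions they show that the paths approaching a set of capacity zero form a null set \cite[Lemma~3.3 and Theorem~3.6]{LPS}. We prove a quantitative estimate of a similar kind for the $3$-energy. It says that the paths between two vertices at distance $N$ can be forced through at most $C\log N$ bottlenecks, see Theorem~\ref{thm:bottlenecks}.

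The second ingredient is topological. Two disjoint squares of the lattice are never linked in a packing, see Lemma~\ref{lem:unlinked}. This is close to a result of Maehara and Oshiro \cite{MO}. Together with the theorem of Conway, Gordon and Sachs it implies that a vertex can escape through a lattice surface only by creating a bottleneck on it, see Proposition~\ref{prop:separation}. Two vertices at distance $N$ are separated by about $N$ disjoint surfaces, so most of these surfaces allow no escape.

\section{Preliminaries}
This section collects elementary facts about the lattice and about packings. We write $|\cdot|$ for the Euclidean norm and $\nm{\cdot}$ for the maximum norm. The letters $C$ and $c$ denote positive absolute constants, which may change from line to line.

\subsection{The lattice}
Vertices $x,y\in\Z^3$ are \emph{neighbors}, written $x\sim y$, if $|x-y|=1$. A \emph{walk} is a finite sequence of successive neighbors, and a \emph{path} is a walk without repetitions. The vertices of a path other than its two ends are its \emph{inner vertices}. A \emph{cycle} is a finite set of edges in which every vertex has even degree. Cycles are added modulo $2$, and every closed walk defines one. A \emph{square} is the boundary of a two-dimensional unit face. Subgraphs are called \emph{disjoint} if they have no common vertex. We put
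$$S_t(u)=\{x\in\Z^3\mid \nm{x-u}=t\}.$$
The squares of $S_t(u)$ are those on the boundary of $u+[-t,t]^3$. We need three facts.
\begin{enumerate}[(L1)]
\item A cycle in a box, i.e.\ a product of three possibly infinite intervals, is a sum of squares in this box.
\item A cycle disjoint from a square $P$ is a sum of squares disjoint from $P$. Indeed, the union of the closed unit cells having no vertex in $P$ is the complement of a bounded open box, and so it is simply connected.
\item The cubes $\{x\mid\nm{x-u}\le k\}$ with $k\geq 1$ are $3$-connected. For every path $\gamma$, so is
$$\gamma^+=\{x\mid \nm{x-y}\le 1\text{ for some }y\in\gamma\}.$$
Indeed, the unit cube is $3$-connected, and so is the union of two $3$-connected graphs with at least three common vertices.
\end{enumerate}

The next lemma is the standard lower bound for the $3$-capacity between two vertices. Its proof uses the method of random paths, see \cite{LP}.

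\begin{lemma}[Short paths]\label{lem:short}
Let $d\in\{2,3\}$, let $N\ge2$ and let $Q\subseteq\Z^d$ be a translate of $\{0,\dots,N\}^d$. For all $v,w\in Q$ and $\rho\colon Q\to[0,\infty)$ there is a path $\gamma$ in $Q$ from $v$ to $w$ with
$$\sum_{y\in\gamma}\rho(y)\le C L_d(N)\Big(\sum_{y\in Q}\rho(y)^3\Big)^{1/3},$$
where $L_2(N)=N^{1/3}$ and $L_3(N)=(\log N)^{2/3}$.
\end{lemma}
\begin{proof}
Choose $z$ uniformly in the convex hull of $Q$. Let $\gamma$ be a path in $Q$ from $v$ to $w$ that stays within distance $2$ of $[v,z]\cup[z,w]$. The segment $[v,z]$ comes within distance $2$ of a vertex $y$ only if $z$ lies in a cone with apex $v$ and aperture at most $C/(1+|y-v|)$. Hence the probability $q(y)$ of $y\in\gamma$ satisfies
$$q(y)\le C(1+|y-v|)^{1-d}+C(1+|y-w|)^{1-d}.$$
This gives $\sum_y q(y)^{3/2}\le C\sum_{k=1}^N k^{-(d-1)/2}\le CL_d(N)^{3/2}$. The expectation of $\sum_{y\in\gamma}\rho(y)$ is $\sum_y q(y)\rho(y)$, and H\"older's inequality finishes the proof.
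\end{proof}

Applying the case $d=2$ to the six sides of a cube yields a discrete form of Gehring's oscillation estimate on spheres \cite{Geh}.

\begin{corollary}[Oscillation on surfaces]\label{cor:osc}
Let $S=S_t(u)$ with $t\geq 1$. Suppose that $f\colon S\to\R^n$ and $\rho\colon S\to[0,\infty)$ satisfy $|f(x)-f(y)|\le\rho(x)+\rho(y)$ for all neighbors $x,y\in S$. Then
$$\diam f(S)\le C\Big(t\sum_{x\in S}\rho(x)^3\Big)^{1/3}.$$
\end{corollary}

\subsection{Packings}
A \emph{ball} in $\R^3\cup\{\infty\}$ is an image of the closed unit ball under a M\"obius transformation. These transformations may reverse orientation.

\begin{definition}[Packing]
A \emph{packing of $\Z^3$} is a family of balls $B_x$, $x\in\Z^3$, with pairwise disjoint interiors such that $B_x$ and $B_y$ are tangent whenever $x\sim y$. A point of $\R^3\cup\{\infty\}$ is an \emph{accumulation point} if each of its neighborhoods meets infinitely many of the balls.
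\end{definition}

No point belongs to three balls of a packing. We say that a packing is in \emph{Euclidean position} if $\infty$ is not on the boundary of any of its balls. In this case at most one ball is unbounded, and such a ball is the complement of an open Euclidean ball. If $B_x$ is bounded, we write $\varphi(x)$ for its center, $r(x)$ for its radius and $\lambda B_x$ for the concentric ball of radius $\lambda r(x)$. If $B_x$ is unbounded, we let $\varphi(x)\in\R^3$ be any of its interior points and regard its radius as infinite.

\begin{lemma}[At most two large balls]\label{lem:two}
For a packing in Euclidean position, a Euclidean ball of radius $s$ meets at most two balls of the packing that have radius at least $7s$.
\end{lemma}
\begin{proof}
Suppose it meets three. Each of them contains a ball of radius exactly $7s$ that still meets it. The three new centers have mutual distances at least $14s$ and lie in a ball of radius $8s$. But among three points of such a ball, two are at distance at most $8\sqrt3\,s<14s$.
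\end{proof}

The following lemma takes the place of the ring lemma of \cite{RS}.

\begin{lemma}[Normalization]\label{lem:normal}
There are absolute constants $c_k>0$, $k\geq 1$, with the following property. Given a packing of $\Z^3$ and $u\in\Z^3$, there is a M\"obius transformation after which $B_u$ is the complement of the open unit ball and
$$r(x)\ge c_k\quad\text{whenever }0<\nm{x-u}\le k.$$
\end{lemma}
\begin{proof}
Fix three neighbors $u_1,u_2,u_3$ of $u$. The M\"obius group of the unit ball is triply transitive on the unit sphere. So we can arrange that $B_u$ is as stated and that its contact points with the $B_{u_i}$ have mutual distances $\sqrt3$.

Let $Q=\{y\mid\nm{y-u}\le k\}$ have $M$ elements, and suppose that some $x\in Q\setminus\{u\}$ has $r(x)<16^{-2M-1}$. For $y\in Q$, the distances from $\varphi(x)$ to the points of $B_y$ form an interval $J_y\subseteq[0,\infty]$. There is $s=16^{-j}$ with $1\le j\le 2M+1$ such that $[s,15s]$ contains no endpoint of any $J_y$. Call $y$ \emph{near} if $J_y\subseteq[0,s)$ and \emph{far} if $J_y\subseteq(15s,\infty]$. Every other $y\in Q$ has $J_y\supseteq[s,15s]$, and by Lemma~\ref{lem:two} there are at most two such vertices.

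The vertex $x$ is near, and no near vertex is a neighbor of a far one. By (L3) there are no far vertices. Since $u$ is not near, at least two of the $u_i$ are near. This gives $\sqrt3\le2s\le 1/8$, a contradiction.
\end{proof}

A packing with the properties in this lemma is called \emph{normalized at $u$}. Finally, we recall an inequality of Bojarski \cite[Lemma~4.2]{Boj}. For every $\lambda\ge1$ there is a constant $C_\lambda$ such that
\begin{equation}\label{eq:boj}
\int_{\R^3}\Big(\sum_i a_i1_{\lambda D_i}\Big)^3\le C_\lambda\int_{\R^3}\Big(\sum_i a_i1_{D_i}\Big)^3
\end{equation}
for all finite families of Euclidean balls $D_i$ and numbers $a_i\ge0$.

\section{Capacity and bottlenecks for paths}\label{sec:bottlenecks}
Here we show that the paths between two vertices cannot all be forced to pass close to many different balls. Throughout the section the packing is in Euclidean position, $v,w\in\Z^3$ satisfy $\nm{v-w}\ge2$, and all balls except possibly $B_v$ or $B_w$ are bounded.

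For a path $\gamma$ from $v$ to $w$, let $U_\gamma$ be the union of the balls of its inner vertices. This set is compact and connected, and it meets both $B_v$ and $B_w$.

\begin{definition}[Bottleneck]
A vertex $x\notin\{v,w\}$ is a \emph{bottleneck} for $v$ and $w$ if $U_\gamma\cap8B_x\ne\emptyset$ for every path $\gamma$ from $v$ to $w$.
\end{definition}

\begin{theorem}[Few bottlenecks]\label{thm:bottlenecks}
Let $\delta>0$ be such that $\diam U_\gamma\ge2\delta$ for every path $\gamma$ from $v$ to $w$. Then at most $C\log\nm{v-w}$ bottlenecks $x$ satisfy $r(x)\le\delta$.
\end{theorem}
\begin{proof}
Let $F$ be a finite set of such bottlenecks. For bounded $B_y$ we define
$$\rho(y)=\sum_{x\in F\colon B_y\subseteq135B_x}\frac{r(y)}{r(x)},$$
and we put $\rho(y)=0$ if $B_y$ is unbounded. The function $g=\sum_{x\in F}r(x)^{-1}1_{135B_x}$ is at least $\rho(y)/r(y)$ on a bounded ball $B_y$. Since the balls have disjoint interiors, \eqref{eq:boj} gives
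\begin{equation}\label{eq:energy}
\sum_y\rho(y)^3\le C\int g^3\le C\int\Big(\sum_{x\in F}r(x)^{-1}1_{B_x}\Big)^3\le C|F|.
\end{equation}

Next we claim that every path $\gamma$ from $v$ to $w$ satisfies
\begin{equation}\label{eq:length}
\sum_{y\in\gamma^+}\rho(y)\ge|F|/2.
\end{equation}
Fix $x\in F$. By Lemma~\ref{lem:two}, at most two balls of radius at least $63r(x)$ meet $9B_x$. By (L3) there is a path $\gamma'\subseteq\gamma^+$ from $v$ to $w$ that uses none of these balls at an inner vertex. Pick $z\in U_{\gamma'}\cap8B_x$. The set $U_{\gamma'}$ is connected and has diameter at least $2r(x)$, so the distance to $z$ takes every value in $[0,r(x)]$ on it. Consequently, the inner vertices $y$ of $\gamma'$ with $\dist(z,B_y)\le r(x)$ satisfy $\sum 2r(y)\ge r(x)$. Their balls meet $9B_x$, hence have radius less than $63r(x)$, and hence lie in $135B_x$. Thus $x$ contributes at least $1/2$ to the sum in \eqref{eq:length}, which proves the claim.

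We apply Lemma~\ref{lem:short} with $d=3$ and $N=\nm{v-w}$ to the function $y\mapsto\sum_{\nm{y'-y}\le1}\rho(y')$. Its $\ell^3$-norm is at most $27$ times that of $\rho$. With \eqref{eq:energy} and \eqref{eq:length} we obtain
$$|F|\le C(\log N)^{2/3}|F|^{1/3},$$
and so $|F|\le C\log N$.
\end{proof}

\begin{remark}
Each summand of $g$ bounds the gradient of a cut-off function around one ball, and its energy is controlled by volume. In \cite{LPS} infinitely many cut-off functions around a polar set are added in order to make every path towards this set infinitely long. Above, $n$ of them produce length of order $n$ at an energy cost of order $n$. The paths through $n$ bottlenecks therefore have $3$-modulus of order at most $n^{-2}$, whereas the lattice provides order $(\log N)^{-2}$.
\end{remark}

\section{Linking and separation}
The aim of this section is a substitute for the Jordan curve theorem. Let a packing in Euclidean position be given.

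We draw an edge $xy$ as a curve from $\varphi(x)$ to the contact point of $B_x$ and $B_y$ and on to $\varphi(y)$. In a bounded ball we follow the radius. In an unbounded ball we follow a polygonal arc that lies in the interior except for its endpoint. Disjoint subgraphs then have disjoint drawings. We write $\lk$ for the linking number modulo $2$ of disjoint closed curves or drawn cycles. It is additive in each argument.

\begin{lemma}[Squares are unlinked]\label{lem:unlinked}
Disjoint squares $P$ and $P'$ satisfy $\lk(P,P')=0$.
\end{lemma}
\begin{proof}
Suppose $\lk(P,P')=1$. Two unit cubes have $P'$ as a face. Their faces opposite to $P'$ lie in planes at distance $2$, so one of these cubes is disjoint from $P$. Its six faces add up to zero. Hence it has a second face $P''$ with $\lk(P,P'')=1$.

We transfer the packing to the unit sphere of $\R^4$ in such a way that the balls of $P$, $P'$ and $P''$ become caps of angular radius less than $\pi/2$. To do so, send an interior point of some other ball to $\infty$, shrink, and project stereographically. We use inversive coordinates, see \cite{Wil}. On $\R\times\R^4$ consider the Lorentz form
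$$\lp{(\zeta_0,\bar\zeta)}{(\zeta_0',\bar\zeta')}=\bar\zeta\cdot\bar\zeta'-\zeta_0\zeta_0'.$$
The cap with center $n$ and angular radius $\theta$ is represented by $\xi=(\cos\theta,n)/\sin\theta$. Two of our caps satisfy $n\cdot n'\le\cos(\theta+\theta')$. Therefore
\begin{equation}\label{eq:lorentz}
\lp\xi\xi=1\quad\text{and}\quad\lp\xi{\xi'}\le-1,
\end{equation}
with equality for tangent caps.

Let $\xi_1,\dots,\xi_4$ and $\xi_1',\dots,\xi_4'$ represent the balls of $P$ and $P'$ in cyclic order.

\emph{Claim.} We have $\xi_1+\xi_3=\xi_2+\xi_4=\xi_1'+\xi_3'=\xi_2'+\xi_4'$, and this vector $\sigma$ satisfies $\lp\sigma\sigma=-4$.

\emph{Proof of the claim.} Put $\mu=-\lp{\xi_1}{\xi_3}$ and $\nu=-\lp{\xi_2}{\xi_4}$. The vectors $\xi_1+\xi_3$ and $\xi_2+\xi_4$ have Lorentz squares $2-2\mu\le0$ and $2-2\nu\le0$, and their product is $-4$. The reverse Cauchy--Schwarz inequality gives
$$(\mu-1)(\nu-1)\le4.$$
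Call a diagonal \emph{short} if its number $\mu$ or $\nu$ is at most $3$. Then at least one diagonal is short, and if one of the numbers equals $3$, both are short. We fill the quadrilateral $\xi_1\xi_2\xi_3\xi_4$ with the two flat triangles sharing a short diagonal, say $\xi_2\xi_4$. For a convex combination $\zeta=\lambda_1\xi_1+\lambda_2\xi_2+\lambda_4\xi_4$ we compute
\begin{equation}\label{eq:triangle}
1+\lp\zeta\zeta=2\lambda_1^2+2(\lambda_2-\lambda_4)^2+2(3-\nu)\lambda_2\lambda_4\ge0.
\end{equation}
The same holds on the other triangle. We fill the quadrilateral of $P'$ in the same way.

The map $\Pi(\zeta_0,\bar\zeta)=\bar\zeta/\max\{\zeta_0,|\bar\zeta|\}$ sends $\{\zeta_0>0\}$ continuously to the closed unit ball of $\R^4$. On the segment between the vectors of two tangent caps we have $\lp\zeta\zeta\ge0$. So $\Pi$ maps this segment to the great circle arc that joins their centers through the contact point. The image of the quadrilateral of $P$ is thus homotopic to the drawing of $P$ within the union of its four open balls and four contact points. The same is true for $P'$, and these two unions are disjoint. Hence the two image curves have odd linking number.

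Such curves cannot bound disjoint singular discs in the four-dimensional ball. We therefore find points $\zeta$ and $\zeta'$ in the two fillings with $\Pi(\zeta)=\Pi(\zeta')$. By \eqref{eq:lorentz} we have $\lp\zeta{\zeta'}\le-1$. If $\Pi(\zeta)$ were on the unit sphere, we would get $\lp\zeta{\zeta'}=|\bar\zeta||\bar\zeta'|-\zeta_0\zeta_0'\ge0$. So it is an interior point, and $\zeta'$ is a positive multiple of $\zeta$. It follows that $\lp\zeta\zeta$ and $\lp{\zeta'}{\zeta'}$ are negative, with product $\lp\zeta{\zeta'}^2\ge1$. By \eqref{eq:triangle} both equal $-1$, and so $\zeta=\zeta'$.

Equality in \eqref{eq:triangle} forces $\nu=3$ and $\zeta=(\xi_2+\xi_4)/2$, and likewise for $P'$. In particular, all four diagonals are short. Repeating the argument for every choice of diagonals proves the claim.

The claim also applies to $P$ and $P''$. The six diagonals of $P$, $P'$ and $P''$ thus give six different pairs $\{\xi,\tilde\xi\}$ with $\xi+\tilde\xi=\sigma$. Different pairs with the same sum are disjoint. The four products between the members of two pairs add up to $\lp\sigma\sigma=-4$, so by \eqref{eq:lorentz} each equals $-1$. Hence the six differences $\xi-\tilde\xi$ are pairwise orthogonal. Each has Lorentz square $8$, so they are linearly independent. This is impossible in dimension five.
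\end{proof}

\begin{remark}
Two closed chains of four balls can be linked. Maehara and Oshiro \cite{MO} showed that this forces the balls of one chain to touch those of the other. The claim above is a version of their result, and the remaining argument excludes this configuration inside a packing of $\Z^3$.
\end{remark}

Conway and Gordon \cite{CG} and Sachs \cite{Sac} proved that every piecewise linear embedding of the complete graph $K_6$ in $\R^3$ contains two disjoint triangles with odd linking number. The conclusion extends to every continuous map $K_6\to\R^3$ under which disjoint triangles have disjoint images. Indeed, a small perturbation turns such a map into a piecewise linear embedding with the same linking numbers.

\begin{proposition}[Separation or bottleneck]\label{prop:separation}
Let $S=S_t(u)$ with $t\ge2$, and let $\nm{v-u}<t<\nm{w-u}$. Assume that all balls except possibly $B_v$ or $B_w$ are bounded. Suppose that some curve $\eta$ in $\R^3$ joins $\varphi(v)$ to $\varphi(w)$ and avoids $\conv\varphi(P)$ for every square $P$ of $S$. Then $S$ contains a bottleneck for $v$ and $w$.

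In particular, this holds if neither $\varphi(v)$ nor $\varphi(w)$ lies in $\conv\varphi(S)$.
\end{proposition}
\begin{proof}
By symmetry we may assume $u=0$ and $w\in O=\{x\mid x_3>t\}$. Put $I=\{x\mid\nm x<t\}$. We split $\{-1,0,1\}^2\times\{t\}\subseteq S$ into four sets, whose first two coordinates are given by
\begin{align*}
X_1&=\{(0,0)\},& X_2&=\{(-1,-1),(-1,0),(-1,1)\},\\
X_3&=\{(0,1),(1,1)\},& X_4&=\{(1,0),(1,-1),(0,-1)\}.
\end{align*}
The sets $I,O,X_1,\dots,X_4$ are connected and disjoint. Any two of them, apart from $I$ and $O$, are joined by an edge. Choose one vertex in each set, taking $v$ in $I$ and $w$ in $O$. Join $\varphi(v)$ and $\varphi(w)$ by $\eta$, and join every other pair by the drawing of a path in the union of the two sets concerned. This defines a map $K_6\to\R^3$. Since $\eta$ avoids the drawing of $S$, disjoint triangles have disjoint images. So two of them have odd linking number. Write $\{i,j,k,l\}=\{1,2,3,4\}$.

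\emph{Case 1: The triangles are $(I,X_i,X_j)$ and $(O,X_k,X_l)$.} The first gives a cycle in $I\cup X_i\cup X_j$. For each of its edges at height $t$, add the vertical square below this edge. The resulting cycle lies in the box $I$. By (L1), the original cycle is therefore a sum of squares in $I\cup X_i\cup X_j$. In the same way the second is a sum of squares in $O\cup X_k\cup X_l$. By Lemma~\ref{lem:unlinked} the linking number is even, so this case does not occur.

\emph{Case 2: The triangles are $(X_i,X_j,X_k)$ and $(I,O,X_l)$.} The first gives a cycle $Z$ in $S$ that is disjoint from $X_l$. The second consists of $\eta$ and a walk $\gamma_0$ from $v$ to $w$ that meets $S$ only in $X_l$. The squares of $S$ tile a sphere, so they split into two classes, each with sum $Z$. Squares sharing an edge outside $Z$ belong to the same class. As $X_l$ is connected, all squares of $S$ that meet $X_l$ belong to one class. The other class then contains a square $P$, disjoint from $\gamma_0$, with
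$$\lk(P,\gamma_0+\eta)=1.$$

Let $x$ be a vertex of $P$ with the largest radius, so that $\conv\varphi(P)\subseteq4B_x$. We show that $x$ is a bottleneck. Let $\gamma$ be a path from $v$ to $w$. If $\gamma$ contains a vertex of $P$, then $U_\gamma$ meets $4B_x$. Otherwise (L2) and Lemma~\ref{lem:unlinked} give $\lk(P,\gamma+\gamma_0)=0$, and thus $\lk(P,\gamma+\eta)=1$. The drawing of $P$ is contractible in $\conv\varphi(P)$, and $\eta$ avoids this set. So the drawing of $\gamma$ contains a point $z\in\conv\varphi(P)$.

If $z\in U_\gamma$, we are done. If not, $z$ lies on the part of the drawing inside one of the end balls, say $B_v$. This ball is bounded, because an unbounded ball does not meet $\conv\varphi(P)$. Hence $z$ lies on a radius of $B_v$ that ends at a point $z'\in U_\gamma$. Since $\varphi(x)\notin B_v$, we get
$$|z-z'|=\dist(z,\partial B_v)\le|z-\varphi(x)|\le4r(x),$$
and so $z'\in8B_x$.

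The last assertion holds because the complement of a compact convex set in $\R^3$ is path connected.
\end{proof}

\section{The boundary is a single point}
We now combine the two previous sections. They yield a maximum principle for the centers, from which the solution of the problem of Benjamini and Schramm follows.

\begin{proposition}[Maximum principle]\label{prop:maximum}
Let $B_u$ be the complement of the open unit ball, and suppose $r(x)\ge\delta>0$ for all $x\sim u$. If $\nm{v-u}\ge 3$, then
$$\varphi(v)\in\conv\varphi(S_t(u))$$
for all but at most $C\log\nm{v-u}+\delta^{-3}$ integers $t$ with $2\le t<\nm{v-u}$.
\end{proposition}
\begin{proof}
The point $\varphi(u)$ lies in none of these convex hulls. By Proposition~\ref{prop:separation}, each exceptional surface $S_t(u)$ contains a bottleneck for $u$ and $v$, and these surfaces are disjoint. Every path $\gamma$ from $u$ to $v$ has a neighbor of $u$ as an inner vertex, so $\diam U_\gamma\ge2\delta$. Theorem~\ref{thm:bottlenecks} bounds the number of bottlenecks of radius at most $\delta$. At most $\delta^{-3}$ balls of larger radius fit into the unit ball.
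\end{proof}

\begin{theorem}[Unique accumulation point]\label{thm:main}
Every packing of $\Z^3$ has exactly one accumulation point $p$, and $p$ lies in none of the balls. Moreover, there is an absolute constant $\alpha>0$ such that, if the packing is normalized at $u$, then $|p|\le1-c$ and
\begin{equation}\label{eq:decay}
B_x\subseteq\{z\mid|z-p|\le C\nm{x-u}^{-\alpha}\}\quad\text{for all }x\ne u.
\end{equation}
\end{theorem}
\begin{proof}
The first assertion is M\"obius invariant. So we may assume that the packing is normalized at $u=0$. For integers $R\ge1$ put
$$V(R)=\sum_{\nm x\ge R}r(x)^3\le1\quad\text{and}\quad E(R)=V(R)-V(2R).$$
By Proposition~\ref{prop:maximum} with $\delta=c_1$, there is an absolute $R_0\ge2$ such that every $v$ with $\nm v\ge2R_0$ has fewer than $\nm v/16$ exceptional values of $t$. Let $R\ge R_0$ and
$$K_R=\conv\{\varphi(v)\mid2R\le\nm v\le4R\}.$$

We first bound the diameter of $K_R$. At least $R/2$ integers $t\in[R,2R)$ satisfy $\sum_{x\in S_t(0)}r(x)^3\le2E(R)/R$. For these $t$, Corollary~\ref{cor:osc} gives $\diam\varphi(S_t(0))\le CE(R)^{1/3}$. Two vertices $v,v'$ with norms in $[2R,4R]$ each have fewer than $R/4$ exceptional values. So for one of these $t$, both $\varphi(v)$ and $\varphi(v')$ lie in $\conv\varphi(S_t(0))$. This shows
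$$\diam K_R\le CE(R)^{1/3}.$$

If $\nm v>4R$, then $\varphi(v)\in\conv\varphi(S_t(0))$ for some $t$ with $\nm v/2\le t<\nm v$. Induction on $\nm v$ gives $\varphi(v)\in K_R$ for all $v$ with $\nm v\ge2R$. Each such $v$ has a neighbor $v'$ with $\nm{v'}\ge2R$, and hence $r(v)\le|\varphi(v)-\varphi(v')|\le\diam K_R$. We arrive at
\begin{equation}\label{eq:tail}
\diam\bigcup_{\nm v\ge2R}B_v\le CE(R)^{1/3}.
\end{equation}
The right side tends to zero, so the closures of these unions decrease to a single point $p$. It is the only accumulation point. Since $p\in K_{R_0}$, the normalization gives $|p|\le1-c_{4R_0}$. In particular $p\notin B_u$, and $u$ was arbitrary.

For the rate we use Widman's hole-filling argument \cite{Wid}. Comparing volumes in \eqref{eq:tail} yields $V(2R)\le C(V(R)-V(2R))$, that is,
$$V(2R)\le\frac{C}{C+1}V(R).$$
Iteration gives $V(R)\le CR^{-3\alpha}$ for an absolute $\alpha>0$. Now \eqref{eq:tail} implies \eqref{eq:decay} for $\nm x\ge2R_0$. For the other $x\neq u$ it holds after enlarging $C$.
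\end{proof}

\begin{remark}
\begin{enumerate}[(a)]
\item The theorem applies to every graph that contains $\Z^3$ as a spanning subgraph. Examples are the contact graphs of lattices in $\R^3$ with a basis of shortest vectors.
\item Having one end and vanishing $3$-capacity at infinity would not suffice. A half-line has both properties, and it can be packed along a spiral that winds towards a circle.
\item We make no claim about packings of $\Z^d$ in $\R^d$ for $d\ge4$. For $d\ge5$ the standard packing is disjoint from its translate by $(\frac12,\dots,\frac12)$. Lemma~\ref{lem:unlinked} rules out such interpenetration in dimension three.
\end{enumerate}
\end{remark}

\section{Quasisymmetric rigidity}
Packings of $\Z^3$ are flexible. One can change the angles of the standard lattice slightly, or give slightly different radii to the even and the odd vertices. In this last section we show that the possible distortion is bounded at all scales. By Theorem~\ref{thm:main} we may move the accumulation point to $\infty$, and then all balls are bounded.

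\begin{theorem}[Rigidity]\label{thm:rigidity}
There is an absolute constant $H$ such that every packing of $\Z^3$ with accumulation point $\infty$ has the following properties.
\begin{enumerate}[(a)]
\item If $x\sim y$, then $r(x)\le Hr(y)$.
\item The map $\varphi$ is quasisymmetric in the sense that
$$\nm{v-u}\le\nm{v'-u}\quad\text{implies}\quad|\varphi(v)-\varphi(u)|\le H|\varphi(v')-\varphi(u)|.$$
\item The balls $HB_x$, $x\in\Z^3$, cover $\R^3$.
\end{enumerate}
\end{theorem}
\begin{proof}
Fix $u\in\Z^3$. After a similarity, $B_u$ is the unit ball. We write $d(x)=|\varphi(x)|$ and $S_t=S_t(u)$. Note that $d(x)\ge1+r(x)$ for $x\ne u$.

(a): Let $\iota$ be the inversion in the unit sphere. The packing $(\iota B_x)$ accumulates at $0$. It arises from a packing normalized at $u$ by a M\"obius transformation of the unit ball that sends $p$ to $0$. Since $|p|\le1-c$, this transformation is $C$-bi-Lipschitz on the unit ball. Hence $\iota B_x$ has radius at least $c$ for $x\sim u$. As $\iota$ expands distances inside the unit ball, we get $r(x)\ge c=c\,r(u)$. This proves (a), since $u$ was arbitrary.

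We prepare the other two parts with three estimates.

\emph{Lower growth bound.} In the same way \eqref{eq:decay} yields
\begin{equation}\label{eq:lower}
\dist(\varphi(u),B_x)\ge c\,r(u)\nm{x-u}^\alpha\quad\text{for }x\neq u.
\end{equation}
This inequality is invariant under similarities. Exchanging the roles of $u$ and $x$ gives
\begin{equation}\label{eq:small}
r(x)\le C\nm{x-u}^{-\alpha}d(x).
\end{equation}

\emph{Upper growth bound.} For $1\le a\le b$ define
$$f(x)=\log\min\{\max\{d(x),a\},b\},\qquad\rho(x)=\max_{y\sim x}|f(x)-f(y)|.$$
By (a) we have $\rho\le C$ at $u$ and its neighbors. For every other $x$ and all $y\sim x$, the numbers $d(x)$ and $d(y)$ are comparable, again by (a). So $\rho(x)\le Cr(x)/d(x)$, and $\rho(x)=0$ unless $a/C\le d(x)\le Cb$. Moreover, $(r(x)/d(x))^3\le C\int_{\frac12B_x}|z|^{-3}\,dz$. Summing over the disjoint balls we obtain
\begin{equation}\label{eq:log}
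\sum_x\rho(x)^3\le C+C\int_{a/C\le|z|\le Cb}|z|^{-3}\,dz\le C\big(1+\log(b/a)\big).
\end{equation}
For $x\ne u$, take $a=1$ and $b=d(x)$. Lemma~\ref{lem:short} with $N=2\nm{x-u}$ gives $\log d(x)\le C(\log N)^{2/3}(1+\log d(x))^{1/3}$. Hence there is an absolute $\beta$ with
\begin{equation}\label{eq:upper}
d(x)\le(2\nm{x-u})^\beta.
\end{equation}

\emph{Bottlenecks towards a distant vertex.} For an integer $R\ge2$ let $m_R=\max\{d(x)\mid\nm{x-u}\le2R\}$. By \eqref{eq:lower} and \eqref{eq:upper} there is a vertex $w_R$ with $2R<\nm{w_R-u}\le R^C$ and $\dist(0,B_{w_R})\ge4m_R$. If $\nm{v-u}\le R$, then $\dist(B_v,B_{w_R})\ge2m_R$. Also $r(x)\le m_R$ for $\nm{x-u}\le2R$. Theorem~\ref{thm:bottlenecks} with $\delta=m_R$ now shows the following.
\begin{itemize}
\item[$(*)$] If $\nm{v-u}\le R$, then at most $C\log R$ of the surfaces $S_t$ with $R<t\le2R$ contain a bottleneck for $v$ and $w_R$.
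\end{itemize}

(b): Let $R=\nm{v'-u}\ge1$. Since $d(v')\ge1$, the bound \eqref{eq:upper} allows us to assume that $R$ exceeds any given absolute constant. We may also assume $d(v)>2d(v')$.

By $(*)$ and Proposition~\ref{prop:separation}, we have $\varphi(v)\in\conv\varphi(S_t)$ for all but $C\log R$ integers $t\in(R,2R]$. For these $t$, some $x\in S_t$ has $d(x)\ge d(v)$.

Next we apply Proposition~\ref{prop:maximum} to the packing $(\iota B_x)$ and the vertex $v'$. The center of $\iota B_x$ has norm $d(x)/(d(x)^2-r(x)^2)$. This is at least $1/d(x)$, and by \eqref{eq:small} it is at most $2/d(x)$ when $\nm{x-u}\ge R/2$. So for all but $C\log R$ integers $t\in[R/2,R)$, some $x\in S_t$ has $d(x)\le2d(v')$.

Consider $f$ and $\rho$ for $a=2d(v')$ and $b=d(v)$, and put $E=\sum_x\rho(x)^3$. In each of the two ranges at least $R/4$ values of $t$ are available. We can thus choose $t_1\in[R/2,R)$ and $t_2\in(R,2R]$ such that $f$ takes the value $\log a$ on $S_{t_1}$ and the value $\log b$ on $S_{t_2}$, and such that $\rho^3$ has sum at most $4E/R$ on each of the two surfaces. By Corollary~\ref{cor:osc}, the oscillation of $f$ on each of them is at most $CE^{1/3}$.

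The two surfaces are joined by at least $R^2$ disjoint straight paths with at most $2R$ vertices each. On one of these paths $\rho^3$ has sum at most $E/R^2$. By H\"older's inequality, $f$ changes by at most $CE^{1/3}$ along it. Together with \eqref{eq:log} this gives
$$\log(b/a)\le CE^{1/3}\le C\big(1+\log(b/a)\big)^{1/3}.$$
Hence $b/a\le C$, which proves (b).

(c): Let $z\in\R^3$. The centers have no accumulation point in $\R^3$, so we can choose $u$ such that $\varphi(u)$ is a center nearest to $z$. As before we arrange that $B_u$ is the unit ball. Fix an absolute $R$ so large that the bound in $(*)$ is less than $R$, and that \eqref{eq:small} gives $d(x)>8r(x)$ for $\nm{x-u}>R$.

For every point $z'$ of the segment $[0,z]$, the origin is still a nearest center. So $z'\in4B_x$ implies $|z'|\le4r(x)$ and thus $d(x)\le8r(x)$. The segment therefore avoids $4B_x$ whenever $\nm{x-u}>R$. In particular, it avoids $\conv\varphi(P)$ for all squares $P$ of the surfaces $S_t$ with $R<t\le2R$.

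If $|z|>m_R$, we can continue the segment to $\varphi(w_R)$ outside the closed ball of radius $m_R$ about the origin, which contains all these convex hulls. By Proposition~\ref{prop:separation}, each of the $R$ surfaces then contains a bottleneck for $u$ and $w_R$. This contradicts $(*)$. Hence $|z|\le m_R\le(4R)^\beta$, and so $z\in HB_u$ for an absolute $H$.
\end{proof}

\begin{remark}
The last step in the proof of (b) follows the usual route from capacity bounds to quasisymmetry, see \cite{Geh,HK}. In that setting the map is assumed to be a homeomorphism. Here Proposition~\ref{prop:separation} and Theorem~\ref{thm:bottlenecks} replace this assumption.
\end{remark}

\end{document}
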